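\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defi}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\AAA}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\bG}{\mathbf G}
\newcommand{\Fg}{\mathfrak g}
\newcommand{\Fs}{\mathfrak s}
\newcommand{\Fw}{\mathfrak w}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Ad}{Ad}
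\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\vol}{vol}

\title{Inner Galois equidistribution in full Hecke orbits, at infinite and supersingular places}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction.}

We study how the Galois conjugates of points in a Hecke orbit are distributed in a Shimura variety. Richard and Yafaev \cite{RY17} determined the limit distributions when the Hecke correspondences involve only a fixed finite set $S$ of primes. For points of Mumford--Tate type we remove this restriction: the primes are arbitrary, and the Hecke orbit may be a generalised one. We also prove a $p$-adic version at places of supersingular reduction.

We keep the conventions of \cite{RY17,RY24}. Thus $(G,X)$ is a Shimura datum, $K=\prod_pK_p$ is a neat compact open subgroup of $G(\AAA_f)$, and $[x,g]$ denotes a point of
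\[
\Sh_K(G,X)=G(\QQ)\backslash X\times G(\AAA_f)/K .
\]
Fix $s=[h,1]$ and let $M$ be the Mumford--Tate group of $h$.

\begin{defi}[\cite{RY24}]
The \emph{generalised Hecke orbit} $\cH(s)$ is the set of points $[\phi\circ h,g]$, where $g\in G(\AAA_f)$ and $\phi\colon M\to G$ is a $\QQ$-morphism with $\phi\circ h\in X$.
\end{defi}

It contains the usual Hecke orbit, and hence every $S$-Hecke orbit $\cH_S(s)$. Since $\phi\circ h$ determines $\phi$, the group $M(\AAA_f)$ acts on $\cH(s)$ by
\[
u\cdot[\phi\circ h,g]=[\phi\circ h,\phi(u)g].
\]

\subsection{The Galois monodromy hypothesis}
Let $E\subset\CC$ be a field over which $[h,1]$ is defined as a point of the Shimura variety of $M$ of level $K\cap M(\AAA_f)$. Then $\Gal(\ol E/E)$ acts on $\cH(s)$ through a representation with values in $K\cap M(\AAA_f)$; see \cite[\S3]{RY24}. Let $U$ be its image.

\begin{defi}
The point $s$ is of \emph{Mumford--Tate type} over $E$ if
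\begin{equation}\label{MT}
\sup_p\,[K\cap M(\QQ_p):U\cap M(\QQ_p)]<\infty .
\end{equation}
\end{defi}

This is the weakly adelic Mumford--Tate hypothesis of \cite{RY24}. It is preserved by finite extensions of $E$. Suppose that $E$ is finitely generated. Then \eqref{MT} holds for special points. In abelian type it follows from the usual Mumford--Tate conjecture at one prime (\cite{CM}, \cite[\S1.1]{RY24}). So in that case it asks no more than the $S$-Mumford--Tate property of \cite{RY17}. It is known, for instance, for all products of abelian varieties of dimension at most $3$ \cite{Lom,Com}.

\subsection{Main theorems}
For $z\in\cH(s)$, let $\mu_z$ be the uniform probability on $\Gal(\ol E/E)\cdot z$. For a weakly special subvariety $Z$, let $\mu_Z$ be its canonical probability. A sequence in $Z$ is \emph{strict} in $Z$ if each smaller weakly special subvariety contains only finitely many of its terms.

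\begin{teo}[Inner equidistribution]\label{T1}
Let $s$ be of Mumford--Tate type over $E$, and let $(s_n)$ be any sequence in $\cH(s)$. After passing to a subsequence, $(s_n)$ is strict in some weakly special subvariety $Z$. Whenever this is the case, the conjugates of $Z$ over $E$ form a finite set $\cF$ of weakly special subvarieties, and
\begin{enumerate}
\item $\mu_{s_n}$ converges tightly to $\frac1{\#\cF}\sum_{Z'\in\cF}\mu_{Z'}$;
\item $\Supp(\mu_{s_n})\subseteq\bigcup_{Z'\in\cF}Z'$ for all $n$.
\end{enumerate}
\end{teo}

\begin{teo}[Topological Andr\'e--Pink--Zannier]\label{T2}
Let $s$ be of Mumford--Tate type over $E$, and let $\Sigma\subseteq\cH(s)$ be stable under $\Gal(\ol E/E)$. Then the closure of $\Sigma$ in the complex topology is a finite union of weakly special subvarieties.
\end{teo}

Let $S$ be any set of primes, finite or not, and let $U_S$ be the projection of $U$ to the places in $S$. For subsets of $\cH_S(s)$ it is enough to assume \eqref{MT} for $U_S$ and $p\in S$. Indeed $U_S\times\prod_{p\notin S}(K_p\cap M(\QQ_p))$ induces the same permutations of $\cH_S(s)$ as $U$, and can replace $U$ in the proofs. For finite $S$ this gives back the $S$-Mumford--Tate case of the two main theorems of \cite{RY17}.

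We turn to finite places. Let $A$ be a principally polarised abelian variety of dimension $g$ over a number field $E$. Fix an embedding $\ol E\subset\CC_p$ at which $A$ has supersingular reduction $\ol A$. Let $J$ be the $\QQ$-group of quasi-isogenies of $\ol A$ that preserve the polarisation. Serre--Tate theory gives a continuous map $J(\QQ)\backslash J(\AAA)\to\cA_g(\CC_p)$, recalled in Section~\ref{ss}. Let $\mu_{A,p}$ be the image of the invariant probability.

\begin{teo}[Supersingular places]\label{T3}
Assume that $A$ satisfies the Mumford--Tate conjecture and that the Hodge classes on its powers are algebraic. Let $A\to A_n$ be isogenies of principally polarised abelian varieties, multiplying the polarisation by integers $d_n\in(\ZZ_p^\times)^2$. If $(A_n)$ is strict in $\cA_g$, then the Galois orbits of the $A_n$ equidistribute in $\cA_g(\CC_p)$ towards $\mu_{A,p}$.
\end{teo}

Both assumptions on $A$ hold when $g\le3$ \cite{MZ,Lom}, and for products of elliptic curves.

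\subsubsection*{What is not proved}
One expects Theorem~\ref{T1} to hold for every point over a finitely generated field. We have not been able to remove \eqref{MT}. For finite $S$, Richard and Yafaev obtain limits on real weakly special submanifolds under the weaker $S$-Shafarevich hypothesis, and we do not extend that statement. Our argument needs the Galois images at the various primes to come from a single group over $\QQ$.

\subsection{Earlier work}
Besides \cite{RY17}, which rests on \cite{RZ}, the closest results are the following. For Galois generic points, Pink \cite{Pink} deduced equidistribution from that of Hecke points \cite{COU,EO}. The Zariski closure in Theorem~\ref{T2} was found by point counting, under \eqref{MT} in \cite{RY24} and unconditionally in abelian type in \cite{RY25}. The $p$-adic distribution of Hecke orbits on the modular curve is treated in \cite{HMR}.

On the homogeneous side, translates of reductive orbits are treated at the real place in \cite{EMS}, and at finitely many places in \cite{RZ,SZ}. Adelic translates of \emph{semisimple} orbits are treated in \cite{GO}. The difficulty for us is the centre of $M$ when the primes involved tend to infinity. For results on tori in small rank, see \cite{ELMV,Kh} and the recent paper \cite{Kim}, which also averages over several split primes.

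Several of our tools are borrowed. Lemma~\ref{tree} is the marking argument of Kleinbock and Margulis \cite{KM}, stated for Harder--Narasimhan polygons as in \cite{dS}. Deducing invariance from the constancy of conditional measures is the method of \cite{KS,Lin}. The idea of conditioning on all data of small complexity was suggested by the entropy decrement argument of \cite{Tao}. The last step of Lemma~\ref{null} is Linnik's separation principle, cf.\ \cite{ELMV}. The auxiliary factor in Section~\ref{lift} is a variant of a device from \cite{EO}.

\subsection{Plan of the article}
Sections~\ref{red} and~\ref{lift} reduce Theorems~\ref{T1} and~\ref{T2} to a homogeneous statement, Theorem~\ref{TH}. Section~\ref{nd} proves a non-divergence estimate that is uniform in the adelic norm. Section~\ref{lim} combines it with Ratner's theorem, which leaves only the case of a torus. That case is settled in Section~\ref{tori}. Section~\ref{ss} proves Theorem~\ref{T3}.

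\section{From strict sequences to inner equidistribution and closures}\label{red}

By \cite{Moo}, a weakly special subvariety $Z$ is the image of $(X_1^+\times\{x_2\})\times\{g_0\}$. Here $(G',X')$ is a Shimura subdatum with adjoint datum $(G_1,X_1)\times(G_2,X_2)$, and $X_1^+$ is a component of $X_1$. Every point of $\cH(s)\cap Z$ can be written as
\begin{equation}\label{rep}
[\phi\circ h,g_0],\qquad \phi\circ h\in X_1^+\times\{x_2\},
\end{equation}
and then $\phi(M)\subseteq G'$.

Suppose that such a point exists. Then $Z$ is the image of a component of a fibre, over an $\ol E$-point, of the $E$-morphism from a Shimura variety of $G'$ to one of $G_2$. Hence $Z$ has finitely many conjugates over $E$, and they are weakly special. Applying this to the subvarieties of $Z$, we get the following.

\begin{lem}\label{conj}
Let $(s_n)$ in $\cH(s)$ be strict in $Z$, and let $Z$ be defined over $E$. Then $(\sigma_ns_n)$ is strict in $Z$ for all $\sigma_n\in\Gal(\ol E/E)$.
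\end{lem}

This lets us replace $U$ by any convenient subgroup, even one of infinite index. We shall prove the next statement.

\begin{prop}\label{sub}
Assume \eqref{MT}, and let $Z$ be a weakly special subvariety meeting $\cH(s)$. There is a closed subgroup $U_0\subseteq U$ such that, for every sequence $(s_n)$ in $\cH(s)$ which is strict in $Z$, the orbits $U_0\cdot s_n$ equidistribute towards $\mu_Z$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{T1}]
Choose $Z$ weakly special of least dimension containing infinitely many terms. These terms form a strict sequence in $Z$. The claims about $\cF$ and conclusion (2) follow from the remarks above.

Suppose first that $Z$ is defined over $E$, and fix a bounded continuous function $f$. The Galois orbit of $s_n$ is a disjoint union of orbits $U_0\cdot\sigma s_n$. Choose $\sigma_n$ for which the average of $f$ on $U_0\cdot\sigma_ns_n$ is farthest from $\mu_Z(f)$. By Lemma~\ref{conj} and Proposition~\ref{sub}, that average tends to $\mu_Z(f)$. Hence so does $\mu_{s_n}(f)$. In general, apply this over a finite Galois extension defining $Z$ to each conjugate of the sequence, and average.
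\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $Y$ be a component of the Zariski closure of $\Sigma$. As $\Sigma$ is countable, $\Sigma\cap Y$ contains a sequence all of whose subsequences are Zariski dense in $Y$. Theorem~\ref{T1} gives a weakly special $Z\supseteq Y$, and by (1) this $Z$ lies in the topological closure of $\Sigma$. Therefore $Z=Y$.
\end{proof}

\section{The adelic lift}\label{lift}

\subsection{The homogeneous statement}
By a \emph{norm} on a $\QQ$-vector space $W$ we mean a Euclidean norm on $W_\RR$ together with a lattice in $W$. The lattice defines a norm at each prime, and tensor constructions inherit norms. For $x\in\mathrm{GL}(W\otimes\AAA)$ and a place $w$, put $\|v\|_{x,w}=\|x_w^{-1}v\|_w$. If $V\subseteq W$ is a subspace and $v$ generates $\det V$, put
\[
\hgt_x(V)=\sum_w\log\|v\|_{x,w}.
\]
This is the logarithm of a covolume. For a $\QQ$-group $H$ without rational characters, we give $[H]=H(\QQ)\backslash H(\AAA)$ its invariant probability.

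\begin{teo}\label{TH}
Let $\bG$ be a simply connected semisimple $\QQ$-group, and fix a norm on $\Fg=\Lie\bG$. Let $H=L\times T$, where $L$ is semisimple and $T$ is a torus with $T(\RR)$ compact. Let $\phi_n\colon H\to\bG$ be $\QQ$-morphisms, let $g_n\in\bG(\AAA)$, and put $\varphi_n=g_n^{-1}\phi_ng_n$. Assume that
\begin{enumerate}
\item[(i)] the real component $\varphi_\infty$ of $\varphi_n$ is independent of $n$, and its centraliser in $\bG(\RR)$ is compact;
\item[(ii)] the infimum of $\hgt_{g_n}(V)$, over the $\phi_n(H)$-stable subspaces $V\subset\Fg$ which are not ideals, tends to infinity.
\end{enumerate}
Then the images $\nu_n$ of the probability of $[H]$ under $y\mapsto\phi_n(y)g_n$ converge tightly to the invariant probability of $[\bG]$.
\end{teo}

The rest of this section deduces Proposition~\ref{sub} from Theorem~\ref{TH}. We may assume $\dim Z>0$.

\subsection{Lifting the points}
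Let $\wt M$, $\wt G_1$, $\wt G_2$ be the simply connected covers of $M^{\rm der}$, $G_1$, $G_2$. Let $T$ be the largest central subtorus of $M$ with compact real points, and put $H=\wt M\times T$. Map $H$ to $M$ by $(m,t)\mapsto mt^e$, where $e$ is a sufficiently divisible integer.

Let $C$ bound the indices in \eqref{MT}, and take $e$ divisible by $C!$. For large $p$ the group $\wt M(\ZZ_p)$ is generated by pro-$p$ subgroups, so $H(\ZZ_p)$ maps into $U$. At the remaining primes $U\cap M(\QQ_p)$ is open. Hence some compact open subgroup $K_H=K_{\wt M}\times K_T$ of $H(\AAA_f)$ maps into $U$.

Let $\phi$ be as in \eqref{rep}. The centre of $M$ has compact real image in $G_1$, so $H$ and $M$ have the same image in $G_1$. Take $e$ also divisible by the degree of the isogeny $\wt G_1\times\wt G_2\times Z(G')^0\to G'$. Then $H\to G'$ lifts along this isogeny. The last two components of the lift are determined by $x_2$ and $X'$, so they do not depend on $\phi$. Shrink $K_H$ so that they send it into $g_0Kg_0^{-1}$.

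Write $s_n=[x_n,g_0]$ as in \eqref{rep}, and let $\psi_n\colon H\to\wt G_1$ be the first component of the lift. The $\psi_n$ lie in finitely many geometric conjugacy classes \cite[Theorem 2.4 and Corollary 2.7]{RY24}, hence in finitely many $\wt G_1(\RR)$-orbits. Treating each orbit separately, we may assume that $\psi_n=r_n\psi_0r_n^{-1}$ with $r_n\in\wt G_1(\RR)$. Then $x_n=r_nx_0$. Define
\[
\pi\colon[\wt G_1]\to\Sh_K(G,X),\qquad y\mapsto[y_\infty x_0,y_fg_0].
\]
By strong approximation, $\pi$ sends the invariant probability to $\mu_Z$. By construction,
\begin{equation}\label{act}
k\cdot s_n=\pi(\psi_n(k)r_n)\qquad(k\in K_H).
\end{equation}

Let $e'$ be the order of $T(\AAA)/T(\QQ)T(\RR)K_T$. The $e'$-th powers in $[T]$ form the image of $T(\RR)\times K_T'$, for some closed subgroup $K'_T\subseteq K_T$. We take $U_0$ to be the image of $K_{\wt M}\times K_T'$. It does not depend on the sequence. Finally put
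\[
\bG=\wt G_1\times\wt M,\qquad \phi_n(m,t)=(\psi_n(m,t^{e'}),m),\qquad g_n=(r_n,1).
\]
Hypothesis (i) holds, because the centraliser fixes the point $(x_0,h)$ of the symmetric domain of $\bG$.

\subsection{Checking the height hypothesis}
Fix a lattice in $\Fg$ on which the Killing form is integral, and use the Hodge norm at $(x_0,h)$. A $\phi_n(H)$-stable subspace $V$ is a Hodge substructure at $(x_n,h)$. It is stable under the Cartan involution, so $\exp(2\hgt_{g_n}(V))$ is the absolute discriminant of the Killing form on $V$. This integer clears the denominators of the orthogonal projector onto $V$. Hypothesis (ii) therefore follows from the next lemma.

\begin{lem}\label{proj}
Let $(s_n)$ be strict in $Z$, and let $N\ge1$. For only finitely many $n$ is there a $\phi_n(H)$-stable subspace of $\Fg$, not an ideal, whose orthogonal projector has denominator dividing $N$.
\end{lem}

\begin{proof}
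Consider the variation of Hodge structures $\End(\Fg)$ over a product $Y_1\times Y_M$ of neat congruence quotients of the domains of $\wt G_1$ and $\wt M$. Multiplied by $N$, the projectors in question are integral Hodge classes of bounded norm. By \cite{CDK}, the locus where such a class exists is a finite union of special subvarieties. Its fibre over the image of $h$ in $Y_M$ is a finite union of totally geodesic subvarieties of $Y_1$. Their images in $Z$ are weakly special \cite{Moo}.

It remains to see that none of them is $Y_1$. Otherwise some non-ideal $V$ would be stable under $(x,h)$ for all $x\in X_1^+$. Its stabiliser in $G_1\times M^{\rm ad}$ would contain $G_1$, as we see by varying $x$. It would then contain the Mumford--Tate group $M^{\rm ad}$ as well, and $V$ would be an ideal.
\end{proof}

\subsection{Returning to the Galois orbit}
Choose an open neighbourhood $B$ of $1$ in $\wt M(\RR)$ such that $B\times K_{\wt M}$ injects into $[\wt M]$, and a non-zero function $\beta\geq0$ in $C_c(B)$. For $f$ bounded and continuous on $\Sh_K(G,X)$, define a function on $[\bG]$ by
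\begin{equation}\label{test}
f^\sharp(y,m)=\beta(m_\infty)\,f\bigl(\pi(y\,\psi_0(m_\infty)^{-1})\bigr)\qquad(m\in B\times K_{\wt M}),
\end{equation}
and by zero elsewhere. Normalise $\beta$ so that $1^\sharp$ has integral $1$. Then $f^\sharp$ has integral $\mu_Z(f)$.

On the other hand, $\psi_n(m_\infty)r_n\psi_0(m_\infty)^{-1}=r_n$, and $\psi_n(T(\RR))$ fixes $x_n$. So by \eqref{act}, $\nu_n(f^\sharp)$ is the average of $f$ on $U_0\cdot s_n$. Thus Theorem~\ref{TH} implies Proposition~\ref{sub}.

\section{Uniform non-divergence}\label{nd}

\subsection{Polygons}
We recall some facts from \cite{Gra}. The height is submodular:
\[
\hgt(V\cap V')+\hgt(V+V')\le\hgt(V)+\hgt(V').
\]
The \emph{polygon} $f$ is the largest convex function on $[0,\dim W]$ with $f(\dim V)\le\hgt(V)$ for all $V$. Suppose that $f(r-1)+f(r+1)-2f(r)=R>0$. Then exactly one subspace $V$ of dimension $r$ has height $f(r)$, and by submodularity all others have height at least $f(r)+R$. We call $V$ a \emph{step} with \emph{gap} $R$. The steps form a flag. The same holds for the other submodular functions used below.

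Let $\dim W\le b$ and $W'=\bigwedge^rW\otimes\bigwedge^rW$. Every subspace $V'$ of $W'$ satisfies
\begin{equation}\label{low}
\hgt(V')\ge\dim V'\cdot\bigl(2f(r)-O(b^3)\bigr).
\end{equation}
This is true even over a number field, with normalised heights. To see it, take a reduced basis of the lattice in $W$. Declaring this basis orthogonal changes the norm by a factor $e^{O(b^2)}$. The induced basis vectors of $W'$ have length at least $e^{2f(r)}$, by Hadamard's inequality. Now apply the product formula to a non-zero Pl\"ucker coordinate of $V'$.

\subsection{The estimate for a torus}
Let $T$ be a $\QQ$-anisotropic torus, split by a Galois number field $F$, and let $\lambda$ be a cocharacter of $T_F$. A representation $W$ of $T$ has \emph{size at most $b$} if $\dim W\le b$ and the weights of $\lambda$ lie in $[-b,b]$. Given a norm on $W$, let $\eta(W,R)$ be the measure of the set of $x\in[T]$ for which $\hgt_x$ has a step with gap at least $R$ that is not $\lambda$-stable.

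\begin{prop}\label{ND}
There is a constant $C_0$, depending only on $F$, with the following property. If $b\ge2$, if $W$ has size at most $b$, and if $R\ge e^{C_0b}$, then $\eta(W,R)\le R^{-1/4}$ for every norm on $W$.
\end{prop}

The idea is that an unstable step is close to a stable subspace at most small primes. This produces an unstable step with a much larger gap in another representation, and we argue by descending induction on the gap.

Put $P=\exp(R^{1/2})$, $k=\lfloor P^{1/2}\rfloor$, $e=2b^2$ and $m=eb^2$. Choose $k$ primes in $[P,2P]$ that split completely in $F$, and for each of them an embedding $F\subset\QQ_p$. All the numerical inequalities below hold once $C_0$ is large.

Fix one of these primes $p$. For a generator $v$ of $\det V$, write $v=\sum v_j$ according to the weights of $\lambda$. Put
\[
\hgt_x^*(V)=\max_{t\in\ZZ_p^\times}\hgt_{x\lambda(t)}(V),
\]
and let $f_x^*$ be its polygon.

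\begin{lem}\label{tree}
The function $\hgt^*_x$ is submodular, and its term at $p$ is $\max_j\log\|v_j\|_{x,p}$. Outside a set of $x$ of measure at most $be/(p-1)$,
\begin{equation}\label{close}
f_x\le f_x^*\le f_x+m\log p .
\end{equation}
\end{lem}

\begin{proof}
Fix $x$. Consider the tree of balls $t(1+p^i\ZZ_p)$, with root $\ZZ_p^\times$. For a ball $B$ let $\hgt_B(V)$ be the maximum of $\hgt_{x\lambda(t)}(V)$ over $t\in B$. Put $\kappa=e\log p$.

Up to a unit factor, $\lambda(t)^{-1}v$ is a polynomial in $t$ of degree at most $e$. Since $p-1>2e$, its supremum on a ball is its Gauss norm. This gives the formula for the term at $p$, and two further facts:
\begin{itemize}
\item on all but at most $e$ children of $B$, the function $t\mapsto\hgt_{x\lambda(t)}(V)$ is constant and equal to $\hgt_B(V)$;
\item every child $B'$ of $B$ satisfies $\hgt_{B'}(V)\ge\hgt_B(V)-\kappa$.
\end{itemize}
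By the first fact the maxima for $V\cap V'$ and $V+V'$ are attained at a common $t$. So $\hgt_B$ is submodular.

With $d=\dim W$ and $r=\dim V$, set
\[
\psi_B(V)=\hgt_B(V)-f_x^*(r)+\kappa\,r(d-r).
\]
This vanishes for $V=0$ and $V=W$. For all other $V$ it is at least $\kappa$ at the root. If $V$ and $V'$ are incomparable, then
\[
\psi_B(V\cap V')+\psi_B(V+V')\le\psi_B(V)+\psi_B(V')-2\kappa .
\]
So, as long as $\psi_B\ge0$, the proper non-zero $V$ with $\psi_B(V)<\kappa$ form a chain.

Now descend the tree at random. The function $\psi_B$ decreases, by at most $\kappa$ at each move. Until $\psi_B$ first takes a negative value the chain only grows, so fewer than $d$ subspaces enter it. A negative value can occur only if one of them decreases again after entering. For each, this has conditional probability at most $e/(p-1)$.

Hence, with probability at least $1-be/(p-1)$, we have $\hgt_{x\lambda(t)}(V)\ge f_x^*(\dim V)-\kappa b^2$ for all $V$. As $f^*_{x\lambda(t)}=f^*_x$, integrating over $x$ gives the lemma.
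\end{proof}

Suppose that \eqref{close} holds and that $V$ is a step of $\hgt_x$ of dimension $r$ and gap at least $R$. Since $R\ge4m\log p$, the function $\hgt^*_x$ has a step $V^*$ of dimension $r$ with gap at least $R/2$. We have $\hgt_x(V^*)\le f_x(r)+m\log p$, so $V^*=V$. It follows that
\begin{equation}\label{comp}
\max_j\|v_j\|_{x,p}\le p^m\|v\|_{x,p}.
\end{equation}

Call $x$ \emph{undecided at $p$} if $\hgt_x^*$ has a step with gap at least $R/2$ for which two of the non-zero numbers $\|v_j\|_{x,p}$ are within a factor $p^m$ of each other.

\begin{lem}\label{undec}
The set of $x$ undecided at $p$ has measure at most $b^{O(1)}\log p/R$.
\end{lem}

\begin{proof}
Fix the dimension $r$. Let $a=\lambda(p)\in T(\QQ_p)$ and consider the points $xa^i$ with $0\le i\le R/(5b^2\log p)$. Between any two of them $\hgt^*$ changes by at most $R/5$. So all steps of dimension $r$ with gap at least $R/2$ at these points are the same subspace. We have $\|v_j\|_{xa^i,p}=p^{ij}\|v_j\|_{x,p}$. Hence that subspace makes at most $(e+1)^2(2m+1)$ of the points undecided. Integrate over $x$ and sum over $r$.
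\end{proof}

\begin{proof}[Proof of Proposition~\ref{ND}]
Put $b'=4^b$. Call $x$ \emph{good} if \eqref{close} holds at all $k$ primes and $x$ is undecided at no more than $k/(6b')$ of them. By the two lemmas and Markov's inequality, the other $x$ have measure at most $\frac12R^{-1/4}$.

Let $x$ be good, and let $V$ be a step of dimension $r$ and gap at least $R$ that is not $\lambda$-stable. Then at least two of the $v_j$ are non-zero. By \eqref{comp} and the definition of undecided, for $i\ne j$ we have
\begin{equation}\label{off}
\|v_i\otimes v_j\|_{x,p}\le
\begin{cases}
p^{2m}\|v\|_{x,p}^2&\text{if $x$ is undecided at $p$,}\\
p^{-m}\|v\|_{x,p}^2&\text{otherwise.}
\end{cases}
\end{equation}

Let $Y\in\End(W_F)$ be the derivative of $\lambda$. Let $c(W)$ be the normalised sum of $\log^+\|Y\|$ over the places of $F$. It is finite, and is unchanged if we move the norm by $x$. We prove the proposition for all $b$ at once, by induction on $\lceil c(W)-R\rceil$.

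\emph{The case $c(W)\le R$.} The vector $Yv\otimes v-v\otimes Yv=\sum(i-j)v_i\otimes v_j$ is non-zero. By \eqref{off} its height is at most
\[
2f_x(r)+c(W)+\log2b-\frac{km\log P}{2[F:\QQ]} .
\]
This contradicts \eqref{low}. So no good $x$ has such a step.

\emph{The inductive step.} Let $W'_r=\bigwedge^rW\otimes\bigwedge^rW$. Let $\Pi$ be the projector of $W_r'\otimes F$ which keeps the tensors of weights $(i,j)$ with $i\ne j$ and kills those with $i=j$. It commutes with $T$. At our $k$ primes, replace the norm of $W'_r$ by
\[
\|w\|'_p=\max\bigl(\|w\|_p,\;p^m\|\Pi w\|_p\bigr),
\]
and write $\hgt'$ for the new height. The new norm does not depend on $x$. The representation $W'_r$ has size at most $b'$. Since all conjugates of $Y$ commute with $\Pi$, we have $c(W_r')\le c(W)+\log 2b$. Put $R'=P^{1/4}$, which exceeds $e^{C_0b'}$. By induction, $\eta(W'_r,R')\le R'^{-1/4}$.

We claim that $\hgt'_x$ has a step with gap at least $R'$ that is not $\lambda$-stable. This gives $\eta(W,R)\le\frac12R^{-1/4}+bR'^{-1/4}\le R^{-1/4}$, as required.

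Suppose that the claim fails. Put $w=v\otimes v$. By \eqref{off},
\[
\hgt'_x(\QQ w)\le2f_x(r)+\frac{km}{2b'}\log2P .
\]
Consider the flag made of $0$, $W'_r$ and the steps with gap at least $R'$. Let $V'$ be its first member containing $w$, and let $V''$ be the preceding one. By submodularity, the slope of the polygon just after $V''$ is at most $\hgt'_x(\QQ w)$. The gaps between $V''$ and $V'$ are smaller than $R'$. Hence
\begin{equation}\label{up}
\hgt'_x(V')\le\dim V'\cdot\Bigl(2f_x(r)+\frac{km}{2b'}\log2P+b'R'\Bigr).
\end{equation}

Let $i>j$ be the two largest weights occurring in $v$. Since $V'$ is $\lambda$-stable, $V'\otimes\QQ_p$ contains the component of $w$ of weight $i+j$. This component is $v_i\otimes v_j+v_j\otimes v_i$. It is fixed by $\Pi$, so its norm has been multiplied by $p^m$, while no norm has decreased. By \eqref{low},
\[
\hgt'_x(V')\ge\hgt_x(V')+km\log P\ge\dim V'\cdot\bigl(2f_x(r)-O(b^3)\bigr)+km\log P .
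\]
As $\dim V'\le b'$, this contradicts \eqref{up}.
\end{proof}

\begin{cor}\label{NDH}
In the setting of Theorem~\ref{TH}, for each $\delta>0$ there is an $R$ with the following property. For every $n$ and every norm on $\Fg$, the set of $y\in[H]$ for which $\hgt_{\phi_n(y)g_n}$ has a step with gap at least $R$ that is not $\phi_n(H)$-stable has measure at most $\delta$.
\end{cor}

\begin{proof}
The group $H$ is generated by finitely many $\QQ$-anisotropic tori, for instance conjugates of an anisotropic maximal torus. It suffices to treat stability under one cocharacter of one such torus $T'$. By (i), the representations $\Ad\circ\phi_n$ have bounded size.

Let $\mathcal E\subset H(\AAA)$ be the exceptional set. Fix a compact set $C\subset H(\AAA)$ covering $[H]$, and a compact set $C'\subset T'(\AAA)$ of positive measure injecting into $[T']$. Then
\[
\vol(C')\vol(\mathcal E\cap C)\le\int_{C'^{-1}C}\vol\{t\in C':ty\in\mathcal E\}\,dy .
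\]
The integrand is $O(R^{-1/4})$, by Proposition~\ref{ND} applied to the norm moved by $\phi_n(y)g_n$.
\end{proof}

\section{Limit measures and Ratner's theorem}\label{lim}

We begin the proof of Theorem~\ref{TH}. By the product formula, a $\phi_n(H)$-stable subspace has the same height at all the points $\phi_n(y)g_n$, and an ideal has constant height. Also, $\phi_n$ is non-trivial on each $\QQ$-simple factor $\bG_i$ of $\bG$. Otherwise Minkowski's theorem would give a line in $\Lie\bG_i$ contradicting (ii).

\subsection{Tightness and genericity}
A step with gap $R$ has height at most $O(1)-R/2$. So, for $R$ and $n$ large, no such step is $\phi_n(H)$-stable. By Corollary~\ref{NDH}, all gaps are smaller than $R$ outside a set of $\nu_n$-measure $\delta$. By Mahler's criterion, $(\nu_n)$ is tight. Passing to a subsequence, let $\nu$ be its limit.

Let $\ell$ be a prime, $\Fw\subseteq\Fg\otimes\QQ_\ell$ a subset and $x\in\bG(\AAA)$. Denote by $V_x(\Fw)$ the smallest $\QQ$-subspace of $\Fg$ whose $\QQ_\ell$-span contains $\Ad(x_\ell)\Fw$.

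\begin{lem}\label{gen}
For each $N\in\Fg\otimes\QQ_\ell$, the subspace $V_x(N)$ is an ideal for $\nu$-almost every $x$.
\end{lem}

\begin{proof}
Let $\hgt^{(i)}$ be the height obtained by adding $\ell^{-i}\ZZ_\ell N$ to the lattice at $\ell$. Suppose that $V=V_x(N)$ is not an ideal. At the point $x$, the quotient norm on $\Fg/V$ does not depend on $i$. No non-zero rational linear form on $V$ vanishes on $\Ad(x_\ell)N$. So the height of each such form increases to infinity with $i$. Up to scalars, only finitely many forms have height below a given bound, so the least of these heights tends to infinity as well. Hence all slopes of $V$ tend to $-\infty$, and $V$ is a step of $\hgt_x^{(i)}$ whose gap tends to infinity.

Suppose that such $x$ form a set of measure greater than $\delta>0$, and take $R$ from Corollary~\ref{NDH}. Consider the set of $x$ for which $\hgt_x^{(i)}$ has a non-ideal step $V$ with gap greater than $R$ and with $\hgt_x(V)<C$. This set is open, and it has $\nu$-measure greater than $\delta$ if $i$ and $C$ are large. The same then holds for $\nu_n$ with $n$ large. By Corollary~\ref{NDH} one of these steps is $\phi_n(H)$-stable, contrary to (ii).
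\end{proof}

\subsection{Using unipotent invariance}
\begin{lem}\label{rat}
Let $\nu'$ be a probability on $[\bG]$. Suppose that it is invariant under some one-parameter unipotent subgroups of $\bG(\QQ_\ell)$, whose Lie algebras span $\Fw\ne0$. If $V_x(\Fw)$ is an ideal for $\nu'$-almost every $x$, then $\nu'$ is invariant under some $\bG_i(\AAA)$.
\end{lem}

\begin{proof}
Choose $i$ such that $\Fw$ projects non-trivially to $\Lie\bG_i$. Divide $[\bG]$ by a compact open subgroup away from $\ell$. We use Ratner's theorem \cite{Ra,MT} in the arithmetic form of \cite[Theorem 2]{Tom}. It says that each ergodic component of $\nu'$ is the homogeneous measure on a set $\Gamma\backslash\Gamma P'x$. Here $P'$ has finite index in $P(\RR\times\QQ_\ell)$, for a $\QQ$-subgroup $P$ with $\Ad(x_\ell)\Fw\subseteq\Lie P\otimes\QQ_\ell$.

By hypothesis $P\supseteq\bG_i$ for almost every component. As the level is arbitrary, $\nu'$ is invariant under the subgroup generated by the unipotent elements of $\bG_i(\QQ_\ell)$. That subgroup is a non-compact direct factor of $\bG(\AAA)$. So the lift of $\nu'$ to $\bG(\AAA)$ is invariant on the left under it, and also under $\bG_i(\QQ)$. Strong approximation \cite[Theorem 7.12]{PR} finishes the proof.
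\end{proof}

We shall establish the following property.
\begin{equation}\label{mix}
\parbox{0.8\textwidth}{The measure $\nu$ is an integral of probabilities, each of which is invariant under some $\bG_i(\AAA)$.}
\end{equation}
This implies Theorem~\ref{TH}, by induction on the number of simple factors. Indeed (i) and (ii) pass to $\bG/\bG_i$, so $\nu$ projects to the invariant probability of each $[\bG/\bG_i]$. By \eqref{mix}, $\nu$ then has a density $\rho=\sum\rho_i$, where $\rho_i$ is a bounded function on $[\bG/\bG_i]$. We have $\int\rho\rho_i=\int\rho_i$ for each $i$. Hence $\int\rho^2=\int\rho=1$, and $\rho=1$.

\subsection{Reduction to a torus}
By Lemmas~\ref{gen} and~\ref{rat}, property \eqref{mix} holds if $\nu$ is invariant under one non-trivial one-parameter unipotent subgroup of some $\bG(\QQ_\ell)$.

Suppose that $d\varphi_n$ is unbounded at a prime $\ell$. Along a subsequence, choose $X_n\to0$ in $\Lie H\otimes\QQ_\ell$ with $d\varphi_n(X_n)\to N\ne0$. The eigenvalues of $d\varphi_n(X_n)$ tend to $0$. So $N$ is nilpotent and $\varphi_n(\exp tX_n)\to\exp tN$ for each $t\in\QQ_\ell$. Thus $\nu$ is invariant under $\exp(\QQ_\ell N)$.

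Otherwise, we may assume that $\varphi_n$ converges at each prime $\ell$ to a morphism $\varphi_\ell$. It lies in the same geometric conjugacy class, because that class is closed. If the $\phi_n$ are non-trivial on $L$, take $\ell$ such that $L$ splits over $\QQ_\ell$. Then $\nu$ is again invariant under a unipotent subgroup.

So we may assume that $H=T$. The orbit maps of $\bG(\QQ_\ell)$ on the conjugacy class are open. Multiplying $g_n$ on the right by elements of $\bG(\AAA_f)$ that tend to $1$, we may therefore assume:
\begin{equation}\label{const}
\text{for each $\ell$, the $\ell$-component of $\varphi_n$ equals $\varphi_\ell$ for large $n$.}
\end{equation}

\section{Unipotent invariance for a torus}\label{tori}

We prove \eqref{mix} when $H=T$ and \eqref{const} holds. Write $x_n(t)=\phi_n(t)g_n$. Let $F$ be a Galois splitting field of $T$.

\subsection{Complexity}
Embed $\bG$ in $\mathrm{SL}_d$. From now on $K=\bG(\widehat\ZZ)$, and $K(Q)$ is its principal congruence subgroup of level $Q$. Let $D_n$ be the denominator of the finite part of $d\varphi_n$, in fixed integral bases. The stable subspace $d\phi_n(\Lie T)$ is not an ideal, so $D_n\to\infty$ by (ii). We use the lower bound for adelic orbits of \cite[Appendix B]{RY24}: for some $c>0$,
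\begin{equation}\label{index}
[T(\widehat\ZZ):T(\widehat\ZZ)\cap\varphi_n^{-1}(K)]\gg D_n^{\,c}.
\end{equation}

For $b\in T(\AAA_f)$, let $|b|_n$ be the least integer $Q\ge1$ such that both matrices $Q\varphi_n(b)^{\pm1}$ are integral. We have $\varphi_n(b)=\sum\chi(b)\pi_\chi$, where the weight projectors $\pi_\chi$ are fixed polynomials in $d\varphi_n$. So there is an integer $q_n\le D_n^{O(1)}$ such that all the $q_n\pi_\chi$ are integral.

Fix a non-principal ultrafilter $\omega$. Limits, and the words ``almost all $n$'', refer to $\omega$. Let $(\Omega,\PP)$ be the ultrapower of $[T]$ with its Loeb probability measure \cite{Loeb}. Every bounded measurable function on $\Omega$ is almost everywhere a limit of uniformly bounded Borel functions on $[T]$, and the integrals converge. Sequences in $T(\AAA)$ act on $\Omega$ and preserve $\PP$. The point
\[
x(t)=\lim x_n(t_n)\in[\bG]
\]
is defined almost surely, and its law is $\nu$.

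Let $\cK$ be the $\sigma$-algebra generated by the \emph{limit characters} $t\mapsto\lim\chi_n(t_n)$, where the $\chi_n$ are characters of $[T]$. Let $\nu_t$ be the conditional law of $x$ given $\cK$. For a prime $\ell$, let $\cS_\ell$ be the group of sequences $(b_n)$ in $T(\AAA_f)$ that are trivial at $\ell$ and satisfy $\log|b_n|_n=o(\log D_n)$.

\begin{lem}\label{spec}
Let $\Phi$ be a bounded measurable function on $\Omega$. Suppose that $\Phi$ is invariant under $\cS_\ell$, and under all sequences in $T(\RR)\times C$, for some compact open subgroup $C$ of $T(\QQ_\ell)$. Then $\Phi$ is $\cK$-measurable, up to null sets.
\end{lem}

\begin{proof}
Write $\Phi=\lim\Phi_n$. After averaging, we may assume that $\Phi_n$ is invariant under $T(\RR)\times C$ and under the $b$ with $b_\ell=1$ and $|b|_n=1$.

Let $\delta>0$. There is an $\epsilon>0$ such that, for almost all $n$,
\begin{equation}\label{alm}
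\|\Phi_n(\cdot\,b)-\Phi_n\|_2\le\delta\qquad\text{whenever } b_\ell=1\text{ and }|b|_n\le D_n^\epsilon .
\end{equation}
Otherwise the smallest counterexamples would form an element of $\cS_\ell$ that moves $\Phi$.

A basis of cocharacters gives morphisms $N_i\colon\mathrm{Res}_{F/\QQ}\mathbb G_m\to T$. Their product is surjective with connected kernel, so its adelic image has finite index in $[T]$. Hence a character $\chi$ of $[T]$ is determined, up to boundedly many choices, by the $\chi\circ N_i$. If $\chi$ occurs in $\Phi_n$, these are ray class characters of $F$ modulo $q=q_n\ell^j$, with $j\geq1$ fixed.

For a prime $\mathfrak p\nmid q$ of $F$ with uniformiser $\varpi$, we have $|N_i(\varpi)|_n\le(\mathrm N\mathfrak p)^{O(1)}$. So there is a $z=D_n^{\epsilon'}$, with $\epsilon'>0$ fixed, such that \eqref{alm} applies to these elements when $z<\mathrm N\mathfrak p\le z^2$. Let $\beta$ be the probability on these primes with weights proportional to $1/\mathrm N\mathfrak p$. The sum of these weights tends to $\log2$.

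Let $h_q$ be the order of the ray class group. By Selberg's upper bound sieve, a ray class contains $O(y/(h_q\log z))$ ideals of norm at most $y$ with no prime factor of norm at most $z$, provided that $y\ge(qz)^{C_1}$. Here the constants depend only on $F$. Fix $m$, independent of $n$, with $z^m\ge(qz)^{C_1}$. By partial summation, the $m$-th convolution power of $\beta$ gives mass $O_m(1/h_q)$ to each class. By Parseval's identity,
\[
\sum_{\psi\bmod q}|\widehat\beta(\psi)|^{2m}=O_m(1).
\]
So all but boundedly many of the $\chi$ satisfy $|\widehat\beta(\chi\circ N_i)|\le\frac12$ for some $i$. By \eqref{alm}, those $\chi$ contribute $O(\delta)$ to $\Phi_n$ in $L^2$, with a constant depending only on $\dim T$. Thus $\Phi$ is within $O(\delta)$ of a finite linear combination of limit characters.
\end{proof}

\subsection{Conditional measures are Haar measures}
Fix a cocharacter $\lambda$ of $T_F$ that pairs non-trivially with every non-zero weight of $T$ on $\Fg$. For each prime $\ell$ split in $F$, put $a=a_\ell=\lambda(\ell)\in T(\QQ_\ell)$. We also write $a$ for $\varphi_\ell(a)$.

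Let $\Theta=\Theta_\ell=\exp\mathcal L\subset K$ be a compact open subgroup of $\bG(\QQ_\ell)$. We take for $\mathcal L$ a small lattice which is the sum of its intersections with the eigenspaces of $\Ad(a)$. The group $\Theta$ acts freely on $[\bG]$. Choose a Borel map $\theta\colon[\bG]\to\Theta$ with $\theta(xk)=\theta(x)k$ for $k\in\Theta$.

Let $\cB$ be the $\sigma$-algebra generated by $\cK$ and by all the functions
\[
t\mapsto f\bigl(x(tb_1),\dots,x(tb_r)\bigr),
\]
where $b_i\in\cS_\ell$ and $f$ is Borel and invariant under the diagonal action of $\Theta$. Let $\Psi(t)$ be the conditional law of $\theta(x(t))$ given $\cB$, and put
\[
\Phi(t)=\theta(x(t))^{-1}\Psi(t).
\]

\begin{lem}\label{haar}
Almost surely, $\Phi(t)$ is the Haar probability of a closed subgroup $\Delta_\ell(t)\subseteq\Theta$ which preserves $\nu_t$. The function $\Delta_\ell$ is $\cK$-measurable and $\cS_\ell$-invariant.
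\end{lem}

\begin{proof}
Let $b$ belong to $\cS_\ell$, or be a sequence in $T(\RR)$. Translation by $b$ preserves $\cB$, and the function $u(t)=\theta(x(tb))\theta(x(t))^{-1}$ is $\cB$-measurable. So $\Psi(tb)=u(t)\Psi(t)$, and $\Phi(tb)=\Phi(t)$.

Next let $b$ be a sequence in a small compact open subgroup of $T(\QQ_\ell)$, and put $k=\lim\varphi_\ell(b_n)\in\Theta$. Then $\Psi(tb)=\Psi(t)k$ and $\Phi(tb)=k^{-1}\Phi(t)k$. Hence Lemma~\ref{spec} applies to the image of $\Phi$ in each finite quotient of $\Theta$. So $\Phi$ is $\cK$-measurable, and in particular $\cB$-measurable.

It follows that $\theta^{-1}\Psi(t)=\Phi(t)$ for $\Psi(t)$-almost every $\theta$. Equivalently, $\Phi(t)$ is invariant under left translation by its own support. So it is the Haar probability of a closed subgroup $\Delta_\ell(t)$.

Finally $x\theta(x)^{-1}$ is $\cB$-measurable. So the law of $x$ given $\cB$ is the uniform measure on $x(t)\Delta_\ell(t)$. Conditioning further on $\cK$ shows that $\Delta_\ell(t)$ preserves $\nu_t$.
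\end{proof}

Let $\Omega_\ell$ be the set of $t$ for which $\Delta_\ell(t)$ centralises $a_\ell$.

\begin{lem}\label{out}
For almost every $t\notin\Omega_\ell$, the measure $\nu_t$ is invariant under some $\bG_i(\AAA)$.
\end{lem}

\begin{proof}
In a Grassmannian of $\Fg\otimes\QQ_\ell$, every orbit of $\Ad(a)$ converges to a fixed point. By Poincar\'e recurrence, an $a$-equivariant map from $\Omega$ to such a Grassmannian almost surely takes $\Ad(a)$-stable values.

We have $\nu_{ta}=\nu_t\cdot a$. So this applies to the Lie algebra $\Fs(t)$ of the stabiliser of $\nu_t$ in $\bG(\QQ_\ell)$. Put $\Fw(t)=(\Ad(a)-1)\Fs(t)$. Since $\log\Delta_\ell(t)\subset\Fs(t)$, we have $\Fw(t)\ne0$ for $t\notin\Omega_\ell$.

In an eigenspace of $\Ad(a)$ in $\Fw(t)$, consider the supremum of the radii of the balls whose exponential preserves $\nu_t$. It is positive, and replacing $t$ by $ta$ multiplies it by a constant other than $1$. By recurrence it is infinite. Thus $\nu_t$ is invariant under one-parameter unipotent subgroups whose Lie algebras span $\Fw(t)$.

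Put $V=V_{x(t)}(\Fw(t))$, and apply the first remark to $\Ad(x(t)_\ell)^{-1}V$. Let $Y$ be the derivative of $\varphi_\ell\circ\lambda$. We find that $\Ad(x(t)_\ell)Y$ normalises $V$. The normaliser of $V$ is defined over $\QQ$, so it contains $V_{x(t)}(Y)$. By Lemma~\ref{gen} this is almost surely an ideal. It equals $\Fg$, because $Y$ is non-zero in each simple factor. So $V$ is almost surely an ideal, and Lemma~\ref{rat} applies to $\nu_t$.
\end{proof}

\subsection{A counting argument}
The next lemma completes the proof of \eqref{mix}, and with it the proofs of Theorems~\ref{TH}, \ref{T1} and~\ref{T2}.

\begin{lem}\label{null}
The intersection of the sets $\Omega_\ell$, over the primes split in $F$, is a null set.
\end{lem}

\begin{proof}
Suppose that it has measure $\alpha>0$, and represent it by Borel sets $I_n\subset[T]$. Let $\delta>0$ be small. We shall cover a positive proportion of $I_n$ by few classes, each of very small measure.

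\emph{Step 1: choice of primes.} Consider a sequence $b_n=a_{\ell_n}^{j_n}$ with $\ell_n\to\infty$ and $\log|b_n|_n=o(\log D_n)$. It belongs to every $\cS_\ell$, so it preserves the intersection. By a diagonal argument there is an $\epsilon>0$ such that, for almost all $n$,
\begin{equation}\label{stay}
\vol(I_na_\ell^j\,\triangle\,I_n)\le\delta\qquad\text{if }\ell\ge1/\epsilon\text{ and }|a_\ell^j|_n\le D_n^\epsilon .
\end{equation}
For fixed $\ell$, \eqref{const} gives $|a_\ell^j|_n\ll_\ell\ell^{C|j|}$, with $C$ independent of $\ell$. Put $J_\ell=\lfloor\epsilon'\log D_n/\log\ell\rfloor$, with $\epsilon'>0$ small in terms of $\epsilon$. Then \eqref{stay} applies for $|j|\le J_\ell$. Fix a finite set $\mathcal P$ of split primes $\ell\ge1/\epsilon$ such that
\begin{equation}\label{len}
D_n^2\le\prod_{\ell\in\mathcal P}\ell^{J_\ell}\le D_n^3 .
\end{equation}

\emph{Step 2: prediction.} Fix $\ell\in\mathcal P$ and put $\Theta'=\Theta\cap a\Theta a^{-1}\cap a^{-1}\Theta a$. Its index in $\Theta$ is at most $\ell^{C}$, after enlarging $C$ independently of $\ell$. On $\Omega_\ell$ we have $\Delta_\ell\subseteq\Theta'$. So there the coset $\theta(x)\Theta'$ is determined by $\Psi$, which is $\cB$-measurable.

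Hence, outside a subset of $\Omega_\ell$ of measure $\delta/3$, this coset is a $\Theta$-invariant function of
\[
\xi(t)=\bigl(x(tb_1),\dots,x(tb_r),\chi_1(t),\dots,\chi_r(t)\bigr).
\]
Here $b_1=1$, the $b_i$ lie in $\cS_\ell$, and the $\chi_i$ are limit characters. The values of $\xi$ at which that function gives the correct coset form a set disjoint from its translates by $\Theta\smallsetminus\Theta'$. Take a compact subset of nearly the same measure and thicken it. We get an open set $O_\ell$, and a neighbourhood $\mathcal N_\ell$ of $1$ in $\bG(\AAA)^r\times(S^1)^r$, such that
\begin{equation}\label{pred}
O_\ell\cdot(\Theta\smallsetminus\Theta')\cdot\mathcal N_\ell\ \cap\ O_\ell=\emptyset .
\end{equation}
Moreover, if $\xi_n$ denotes the corresponding map on $[T]$, then for almost all $n$ the set of $t\in I_n$ with $\xi_n(t)\notin O_\ell$ has measure at most $\delta$.

For $\ell\in\mathcal P$ and $|j|\le J_\ell$, say that $(\ell,j)$ is \emph{bad} for $t$ if $\xi_n(ta_\ell^j)\notin O_\ell$. By \eqref{stay}, a given pair is bad on a subset of $I_n$ of measure at most $2\delta$. By \eqref{len}, Markov's inequality and tightness, there is a set $I'_n\subseteq I_n$ of measure at least $\alpha/2$ on which $x_n(t)$ stays in a fixed compact set and
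\begin{equation}\label{few}
\sum_{(\ell,j)\text{ bad}}\log\ell\ll\frac\delta\alpha\log D_n ,
\end{equation}
with an absolute implied constant.

\emph{Step 3: few classes.} Partition $I'_n$ into cells. In each cell we ask that $x_n(t)=y\,g(t)$, with $y$ fixed, $g(t)_\infty$ close to $1$, $g(t)_f\in K(Q_n)$ and $g(t)_\ell\in\Theta_\ell$ for $\ell\in\mathcal P$. We also ask that the characters of Step~2 vary little on the cell, and that the cell lie in one member of a fixed fine cover of $[T]$.

Only finitely many $b_i$ occur, and each has $\log|b_{i,n}|_n=o(\log D_n)$. So we may choose $Q_n=D_n^{o(1)}$, and $D_n^{o(1)}$ cells, with the following property. If $t,t'$ lie in one cell and $g=g(t)^{-1}g(t')$, then for all $\ell\in\mathcal P$ and all $j$,
\[
\xi_n(t'a^j)\in\xi_n(ta^j)\cdot(a^{-j}g_\ell a^j)\cdot\mathcal N_\ell .
\]
This uses that $a^j$ commutes with the components of $g$ away from $\ell$, and that the $b_i$ are trivial at $\ell$.

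Put $t$ and $t'$ in the same \emph{class} if they lie in the same cell, have the same bad pairs, and give the same cosets $g(t)_\ell a^j\Theta$ for all $\ell\in\mathcal P$ and $|j|\le J_\ell$.

Suppose that two points of a cell give the same coset at $j$. Then $a^{-j}g_\ell a^j\in\Theta$. If $(\ell,j)$ is bad for neither point, this element lies in $\Theta'$ by \eqref{pred}, so the cosets at $j\pm1$ agree too. At a bad pair there are at most $\ell^C$ ways to continue. There are $O(\log D_n)$ pairs in all. So by \eqref{few} the number of classes is at most $D_n^{\delta'+o(1)}$, where $\delta'\to0$ as $\delta\to0$.

\emph{Step 4: each class is small.} Let $t$ and $t'$ lie in one class. Lift them to $T(\AAA)$ so that $t'=t\tau$, with $\tau_\infty$ close to $1$ and $\tau_f\in T(\widehat\ZZ)$. There is a $\gamma\in\bG(\QQ)$ with $\gamma x_n(t')=x_n(t)g$.

For $\ell\in\mathcal P$ we have $g_\ell\in a^j\Theta a^{-j}$ whenever $|j|\le J_\ell$. So $g_\ell$ is within $O_\ell(\ell^{-J_\ell})$ of the centraliser of $\varphi_\ell(T)$. For $X$ in a fixed basis of $\Lie T$,
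\[
\Ad(x_n(t))^{-1}\bigl(\Ad(\gamma)-1\bigr)d\phi_n(X)=\bigl(\Ad(g)-1\bigr)d\varphi_n(X).
\]
The product over all places of the norms of the right-hand side is $O(D_n\prod\ell^{-J_\ell})$, which tends to $0$ by \eqref{len}. Since $x_n(t)$ stays in a compact set, the rational vector $(\Ad(\gamma)-1)d\phi_n(X)$ must vanish. So $\gamma$ centralises $\phi_n(T)$.

Now $g_n^{-1}\gamma g_n=g\,\varphi_n(\tau)^{-1}$, and the two factors commute. At each prime both have integral eigenvalues, and at infinity both are close to $1$. Hence all eigenvalues of $\gamma$ equal $1$. By (i), $\gamma$ lies in a compact real group, so $\gamma=1$. Therefore $\varphi_n(\tau_f)=g_f\in K$. By \eqref{index}, the class has measure $O(D_n^{-c})$.

We conclude that $\alpha/2\le D_n^{\delta'-c+o(1)}$ for almost all $n$. This is absurd when $\delta$ is small.
\end{proof}

\section{Equidistribution at supersingular places}\label{ss}

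We prove Theorem~\ref{T3}. The argument is that of Section~\ref{lift}, with $p$ playing the part of the real place. We may enlarge $E$. Hypothesis \eqref{MT} holds by \cite{CM}. Write $\AAA^p$ for the finite adeles away from $p$.

\subsection{Uniformisation}
The group $J$ is a form of $\mathrm{Sp}_{2g}$ with $J(\RR)$ compact. Specialisation identifies $J(\AAA^p)$ with $\mathrm{Sp}_{2g}(\AAA^p)$, and $J(\QQ_p)$ is the group of self-quasi-isogenies of the polarised group $\ol A[p^\infty]$.

An element $y\in J(\AAA_f)$ defines a principally polarised variety isogenous to $\ol A$, whose $p$-divisible group is identified with $\ol A[p^\infty]$ through $y_p$. Lift this variety along $A[p^\infty]$ by the Serre--Tate theorem. This defines the continuous map
\[
\pi\colon[J]\to\cA_g(\CC_p),
\]
which is a restriction of the uniformisation of \cite[Chapter 6]{RaZi}. It ignores the real component. When $y_p=1$, the point $\pi(y)$ is the Hecke translate of $A$ by $y$. The map extends to the group $\wt J$ of similitudes, and scalars in $\ZZ_p^\times$ do not change its value.

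Write $A_n=\pi(u_n)$, where $u_n\in\wt J(\AAA^p)$ has multiplier $d_n^{-1}$. Positive definite quaternionic hermitian forms of a given rank over $\QQ$ are all isomorphic. So there is a $\gamma_n\in\wt J(\QQ)$ with multiplier $d_n$. Complete $u_n$ by the scalars $d_n^{-1/2}$ at $p$ and at infinity. Then $r_n=\gamma_nu_n$ lies in $J(\AAA)$.

\subsection{Transfer of the Mumford--Tate group}
Put $\mathfrak e=\End H_1(A,\QQ)$ and $\mathfrak e'=\End(\ol A)\otimes\QQ$, so that $\mathfrak e\otimes\AAA^p=\mathfrak e'\otimes\AAA^p$. An $M$-invariant tensor in $\mathfrak e^{\otimes j}$ is algebraic by assumption. Its specialisation therefore has rational intersection numbers with $\mathfrak e'^{\otimes j}$, independent of $\ell$. So it belongs to $\mathfrak e'^{\otimes j}$.

The identity component of the stabiliser of these tensors in $J$ is a reductive $\QQ$-group. It coincides with the Hodge group of $A$ over $\AAA^p$, and it has the same rational invariants. Its connected centre is the same torus $T$, which lies in $\End(A)\otimes\QQ$. Let $L$ be the simply connected cover of its derived group. Put $H'=L\times T$, so that $H'(\AAA^p)=H(\AAA^p)$, and let $\psi\colon H'\to J$ be the map $(m,t)\mapsto mt^e$.

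Choose a product level $K_L\times K_T$ whose prime-to-$p$ part maps into $U$. Take the $p$-part of $K_T$ so small that it acts by automorphisms of $A[p^\infty]$. Define $e'$ and $K'_T$ as in Section~\ref{lift}, and let $U_0$ be the image of the prime-to-$p$ projection of $K_L\times K_T'$. We apply Theorem~\ref{TH} to
\[
\bG'=J\times L,\qquad\phi_n(m,t)=(\gamma_n\psi(m,t^{e'})\gamma_n^{-1},m),\qquad g_n=(r_n,1).
\]
The components of $\varphi_n$ at $p$ and at infinity do not depend on $n$, and (i) holds.

To check (ii), note that equality of the invariants gives an isomorphism of $\QQ$-algebras
\[
\End_{H'}(\Lie J\oplus\Lie L)\simeq\End_H(\mathfrak{sp}_{2g}\oplus\Lie\wt M),
\]
compatible with the identifications over $\AAA^p$. The Killing form of $\bG'$ is definite. So a stable subspace of bounded height has an orthogonal projector with bounded denominators in the lattice moved by $g_n$. Conjugate it by $\gamma_n^{-1}$ and transfer it to the right-hand algebra. Away from $p$, its denominators in the lattice moved by $u_n$ are unchanged. At $p$ they remain bounded, because the lattices at $p$ are fixed on both sides. Being an ideal can be tested over any $\QQ_\ell$. So (ii) follows from Lemma~\ref{proj} with $Z=\cA_g$.

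\subsection{Conclusion}
Use the test function \eqref{test}, with $\psi(m_p)^{-1}$ in place of $\psi_0(m_\infty)^{-1}$. As before, Theorem~\ref{TH} shows that the orbits $U_0\cdot A_n$ equidistribute towards $\mu_{A,p}$. The same applies to every sequence of conjugates $\sigma_nA_n$, since it is strict and has the same multipliers $d_n$. The argument of Section~\ref{red} then gives equidistribution of the full Galois orbits. This proves Theorem~\ref{T3}.\qed

\end{document}
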